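\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Qn}[Thm]{Question}
\newtheorem*{Restatement}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{Df}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\define}[1]{\emph{#1}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\init}{in}

\title{On Gr\"obner bases of normal toric ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every constant $C$ there is a lattice polytope $P$ with the integer decomposition property such that every Gr\"obner basis of its toric ideal has an element of degree greater than $C \dim P$. It follows that a normal toric ideal need not have any Cohen--Macaulay initial ideal. This answers two questions of Sturmfels in the negative. The examples are built from a Cayley sum of simplices by chimney constructions. One step of the proof realizes any collection of saturated faces of a vector configuration as faces of a normal configuration.
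\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the degrees of Gr\"obner bases of normal toric ideals. Our main result is that the least such degree is not bounded by any linear function of the dimension. We deduce it from two further results. One is an obstruction for Cayley sums, in which the total polytope need not be normal. The other restores normality without disturbing the obstruction.

A lattice polytope $P$ has the \define{integer decomposition property} (IDP) if, for every $k \geq 1$, each lattice point of $kP$ is a sum of $k$ lattice points of $P$. Its \define{toric ideal} $I_P$ lies in a polynomial ring, over an arbitrary field, with one variable for each lattice point of $P$. If $P$ is IDP of dimension $d$, then $I_P$ is Cohen--Macaulay \cite{Hochster} and is generated in degree at most $d+1$ \cite[Theorem 13.14]{GBCP}. Neither property need survive the passage to an initial ideal, however the term order is chosen.

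\begin{Thm}\label{thm:main}
For every $C > 0$ and all sufficiently large $d$, there is a $d$-dimensional IDP lattice polytope $P$ such that every Gr\"obner basis of $I_P$, for every term order, contains an element of degree greater than $Cd$. Moreover, $P$ may be chosen to have no lattice points other than its vertices.
\end{Thm}

\begin{Cor}\label{cor:CM}
In every sufficiently large dimension, there is an IDP lattice polytope $P$ such that no monomial initial ideal of $I_P$ is Cohen--Macaulay.
\end{Cor}

\noindent
These statements settle a pair of questions raised by Sturmfels in the 1990s (see \cite[Chapter 13]{GBCP} and \cite{Equations}), which are the subject of the paper \cite{OT} of O'Shea and Thomas. We state them for polytopes.

\begin{Qn}[Sturmfels]\label{qn:sturmfels}
Let $P$ be an IDP lattice polytope of dimension $d$.
\begin{enumerate}[(a)]
\item Does $I_P$ have a Gr\"obner basis of degree at most $d+1$?
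\item Does $I_P$ have a Cohen--Macaulay monomial initial ideal?
\end{enumerate}
\end{Qn}

\noindent
Both answers are affirmative if $P$ has a regular unimodular triangulation. Ohsugi and Hibi \cite{OH} showed that an IDP polytope need not have one. O'Shea and Thomas \cite{OT} extended both affirmative answers to the larger class of $\Delta$-normal configurations. As far as we know, neither question has been answered in general before. We say more about earlier work in Section~\ref{sec:literature}.

Curtis, Le and Lowen \cite{CLL} use Cayley sums to turn a statement about several polytopes into a statement about one, and chimneys to carry covering properties from one dimension to the next. In this way they obtain quadratic triangulations, and hence quadratic Gr\"obner bases. Like them we use Cayley sums, and two of our constructions resemble chimneys, but we have the opposite purpose. The Cayley sum assembles many faces, each with a good term order, so that no order is good for all of them. The terminology of the next two theorems is explained in Section~\ref{sec:prelim}.

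\begin{Thm}\label{thm:cayley}
Let $h$ and $K$ be positive integers with $12K < 2^h$. There exist a Cayley configuration $A$ of lattice simplices, a union $H$ of cells containing $4h$ variables in all, and a family $\mathcal G$ of saturated faces of $A$, with the following properties.
\begin{enumerate}[(a)]
\item The toric ideal of each $G \in \mathcal G$ has a squarefree initial ideal.
\item For every term order, some $G \in \mathcal G$ has a critical monomial of degree at least $K$ in the variables of $H$.
\end{enumerate}
\end{Thm}

\noindent
The point is that $K$ may be exponentially larger than $|H|$. We do not claim that $A$ is normal. A chimney takes care of this at the cost of a single variable of positive height.

\begin{Thm}\label{thm:chimney}
Let $A$ be a configuration in a lattice $M$ with variable set $X$, and let $G_1, \dots, G_m$ be saturated faces of $A$, where $m \geq 1$. Let $w \colon M \to \Z$ be a linear functional such that $w(Ax) = 1$ for $x$ in a subset $H \subseteq X$ and $w(Ax) = 0$ for $x \in X \setminus H$. Then there is a normal configuration $A'$ in $M \oplus \Z$, with variable set $X' \supseteq X$, such that:
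\begin{enumerate}[(a)]
\item $A'x = (Ax, w(Ax))$ for all $x \in X$;
\item each $G_j$ is a face of $A'$;
\item the last coordinate equals $1$ on exactly $|H|+1$ variables and $0$ on all the others.
\end{enumerate}
\end{Thm}

\noindent
We have no control over the number of variables of height $0$, and we need none. A second chimney construction replaces each variable by a product of new ones. If the variables of height $1$ receive far more factors than the rest, then they account for almost all of the dimension of the resulting polytope.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes our conventions on configurations, initial ideals and Cayley sums. Theorem~\ref{thm:cayley} is proved in Section~\ref{sec:cayley}. Section~\ref{sec:chimneys} contains the two chimney constructions, and ends with the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:CM}. In Section~\ref{sec:literature} we restate the main theorem in terms of integer programming, compare it with earlier work, and record what it leaves open.

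\subsection*{AI disclosure}
This paper was written by an AI model, Anthropic's Claude.

\section{Preliminaries}\label{sec:prelim}

\subsection{Configurations}
Let $X$ be a finite set, whose elements we call \define{variables}. We identify each variable with the corresponding basis vector of $\Z^X$. A \define{configuration} in a lattice $M$ is a linear map $A \colon \Z^X \to M$ such that some linear functional is positive on all the vectors $Ax$ with $x \in X$. It is \define{graded} if some functional $M \to \Z$ takes the value $1$ on all of them. The elements of $\ker A$ are the \define{relations} of $A$.

For $G \subseteq X$, we write $\Cone(G)$ for the real cone generated by the vectors $Ax$ with $x \in G$. We say that $G$ is \define{saturated} if
\[
    \Cone(G) \cap M = A(\N^G),
\]
and that $A$ is \define{normal} if $X$ is saturated. If $A$ is graded and normal, then the vectors $Ax$ are the lattice points of an IDP polytope in the affine hyperplane of degree $1$.

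A subset $G \subseteq X$ is a \define{face} of $A$ if some linear functional $M \to \Z$ vanishes on $Ax$ for $x \in G$ and is positive on $Ax$ for $x \notin G$. We regard a face as a configuration in its own right.

By Gordan's lemma, the lattice points of a pointed rational cone form a finitely generated monoid. Its irreducible elements form a finite generating set, the \define{Hilbert basis} of the cone.

\subsection{Initial ideals}
We write monomials additively, as elements of $\N^X$. Thus $u'$ \define{divides} $u$ if $u' \leq u$ in each coordinate, and $u$ is \define{squarefree} if its coordinates lie in $\{0,1\}$. The \define{fiber} of a monomial $u$ is the finite set $(u + \ker A) \cap \N^X$. The \define{toric ideal} $I_A$ is spanned by the differences of monomials lying in a common fiber.

A term order $\succ$ on $\N^X$ extends uniquely to a total order on $\Q^X$ which is compatible with addition and with multiplication by positive rationals. We will compute in this ordered vector space, and we write $|u|$ for the larger of $u$ and $-u$. The symbols $\geq$ and $\leq$ between vectors always refer to the coordinatewise order.

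A monomial is \define{standard} if it is the smallest element of its fiber with respect to $\succ$. The initial ideal $\init_\succ I_A$ is spanned by the monomials which are not standard. We call a monomial \define{critical} if it is not standard but all its proper divisors are. The critical monomials are the minimal generators of $\init_\succ I_A$, so each of them is the leading monomial of an element of every Gr\"obner basis for $\succ$.

If $G$ is a face, then the fiber of a monomial supported on $G$ consists of monomials supported on $G$. This gives the following standard fact; compare \cite{OHH}.

\begin{Fact}\label{fact:face}
Let $G$ be a face of $A$ and let $\succ$ be a term order on $\N^X$. A monomial which is critical for $G$, with respect to the restriction of $\succ$, is critical for $A$.
\end{Fact}

\subsection{Cayley sums}
Let $(C_i)_{i \in I}$ be a finite family of finite subsets of a lattice $N$, called \define{cells}. Their \define{Cayley configuration} has a variable $(i,q)$ for each $i \in I$ and $q \in C_i$, and is given by
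\[
    A(i,q) = (q, \epsilon_i) \in N \oplus \Z^I,
\]
where $(\epsilon_i)$ is the standard basis of $\Z^I$. It is graded, and the convex hull of its vectors is the Cayley sum of the polytopes $\Conv C_i$. We call $q$ the \define{position} of the variable $(i,q)$. We speak of a Cayley configuration \define{of lattice simplices} if each cell is affinely independent.

A vector $u \in \Z^X$ is \define{balanced} if its coordinates sum to zero on each cell. Its \define{displacement} is then $\sum u_{(i,q)}\, q \in N$. The relations of $A$ are the balanced vectors of displacement zero.

\begin{Fact}\label{fact:cayley_face}
Let $J \subseteq I$ and let $\varphi \colon N \to \Z$ be linear. The variables $(i,q)$ such that $i \in J$ and $q$ minimizes $\varphi$ on $C_i$ form a face.
\end{Fact}
\begin{proof}
Extend $\varphi$ to $N \oplus \Z^I$ by sending $\epsilon_i$ to $-\min_{C_i} \varphi$ if $i \in J$, and to $1 - \min_{C_i} \varphi$ otherwise.
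\end{proof}

\noindent
Subtracting $A(i,0)$ from the other vectors of the $i$-th cell shows:

\begin{Fact}\label{fact:basis}
Let $G$ be a set of variables which contains a variable of position $0$ in each cell that it meets. Suppose that the positions of its remaining variables are distinct and form part of a basis of $N$. Then the vectors $Ax$ with $x \in G$ are distinct and form part of a basis of $N \oplus \Z^I$.
\end{Fact}

\section{The obstruction}\label{sec:cayley}

In this section we prove Theorem~\ref{thm:cayley}. We first describe a small configuration which has a large critical monomial whenever one of its two relations is much larger than the other in the term order. We then build a Cayley sum in which this happens on some face.

\subsection{Gears}

\begin{Df}\label{df:gear}
Let $A$ be a configuration in $M$ and let $G \subseteq X$. A \define{$K$-gear} on $G$ is a pair of relations supported on $G$ of the form
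\[
    g = y + a - a', \qquad r = Ky + b - b',
\]
subject to the following conditions.
\begin{enumerate}[(i)]
\item $y$ is a variable, $a, a', b, b'$ are nonzero squarefree monomials, and these five vectors have pairwise disjoint supports.
\item $g$ and $r$ form a basis of the lattice of relations supported on $G$.
\item $A(\Z^G)$ is a direct summand of $M$.
\end{enumerate}
\end{Df}

\begin{Lm}\label{lm:gear}
Let $(g,r)$ be a $K$-gear on $G$.
\begin{enumerate}[(a)]
\item The set $G$ is saturated.
\item For some term order, the critical monomials of $G$ are $a'$ and $b'$.
\item If a term order satisfies $r \succ Kg \succ 0$, then $Ka' + b$ is critical for $G$.
\end{enumerate}
\end{Lm}

\begin{proof}
(a) Let $q \in \Cone(G) \cap M$. Then $q = A\lambda$ for some real vector $\lambda \geq 0$ supported on $G$. By (iii), we also have $q = Au$ for some $u \in \Z^G$. After adding integer multiples of $g$ and $r$ to $u$, we may assume that the least coordinate of $u$ on the support of $a'$ is $0$, and likewise on the support of $b'$. In particular, $u$ is nonnegative on these two supports. By (ii), we have $u = \lambda + \alpha g + \beta r$ for some $\alpha, \beta \in \R$. A coordinate in the support of $a'$ at which $u$ vanishes gives $\alpha \geq 0$, and in the same way $\beta \geq 0$. Off the supports of $a'$ and $b'$, the vectors $\lambda$, $g$ and $r$ are all nonnegative. Hence $u \geq 0$.

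(b) Take a lexicographic order whose two largest variables divide $a'$ and $b'$ respectively. Then $g \prec 0$ and $r \prec 0$, so neither $a'$ nor $b'$ is standard. Suppose that $u \in \N^G$ is divisible by neither. Then $u + \alpha g + \beta r \geq 0$ forces $\alpha \leq 0$ and $\beta \leq 0$, and so $u + \alpha g + \beta r \succeq u$. Thus $u$ is standard.

(c) We have $(Ka' + b) - (Ka + b') = r - Kg \succ 0$, so $Ka' + b$ is not standard. Let $u$ be a proper divisor of it, and let $u + \alpha g + \beta r$ lie in the fiber of $u$, where $\alpha, \beta \in \Z$. The monomial $u$ vanishes on $y$ and on the supports of $a$ and $b'$. These coordinates give
\[
    \alpha + K\beta \geq 0, \qquad \alpha \geq 0, \qquad \beta \leq 0.
\]
Suppose that $\beta \leq -1$. Then $\alpha \geq K$, and the coordinates in the supports of $a'$ and $b$ give $u \geq Ka' + b$, a contradiction. So $\beta = 0$, and $u + \alpha g \succeq u$. Hence $u$ is standard.
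\end{proof}

\subsection{The Cayley sum}
Fix $h$ and $K$ with $12K < 2^h$. Let $V = \{0,1\}^h$ and $n = |V| = 2^h$. Note that $n$ is divisible by $4$.

The construction has two \define{sides}, numbered $1$ and $2$, which are copies of one another. We describe one side and omit its number from the notation. It has a lattice with basis
\[
    e_0, e_1, \dots, e_h, \qquad f_{v,k} \quad (v \in V,\ 1 \leq k \leq K),
\]
and the following cells.
\begin{itemize}
\item For $1 \leq i \leq h$, the \define{heavy} cell $\{0, e_i\}$. Its variables are called $t_i$ and $t_i'$, in this order.
\item For $v \in V$ and each sign $\sigma \in \{+,-\}$, the cell
\[
    S_v^\sigma = \Big\{ 0,\ \ e_0 + \sum_{i=1}^h v_i e_i,\ \ \sigma f_{v,1},\ \dots,\ \sigma f_{v,K} \Big\}.
\]
Its variables are called $y_v^\sigma, z_v^\sigma, x_{v,1}^\sigma, \dots, x_{v,K}^\sigma$, in this order.
\end{itemize}
Consider the balanced vectors
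\[
    F_v^\sigma = z_v^\sigma - y_v^\sigma - \sum_{i=1}^h v_i (t_i' - t_i),
    \qquad
    E_{v,k}^\sigma = \sigma\,(x_{v,k}^\sigma - y_v^\sigma).
\]
Their displacements are $e_0$ and $f_{v,k}$ respectively, whatever the sign $\sigma$.

\begin{Df}\label{df:path}
A \define{path} on a given side is a vector of one of the two forms
\[
    F_u^\tau \qquad \text{or} \qquad \sum_{u \in V} E_{u,k(u)}^{\tau(u)},
\]
where $u \in V$ and $\tau$ is a sign in the first case, and $k \colon V \to \{1, \dots, K\}$ and $\tau \colon V \to \{+,-\}$ are arbitrary functions in the second.
\end{Df}

\noindent
Paths are balanced, and their coordinates lie in $\{0, \pm 1\}$.

Let $N$ be the direct sum of the lattices of the two sides. We add one last family of cells in $N$, which belong to neither side.
\begin{itemize}
\item For each side, each $v \in V$, and each $\delta \in N$ which is the displacement of a path on the \emph{opposite} side, the \define{connector}
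\[
    \Big\{ 0,\ \ \sum_{k=1}^K f_{v,k} - \delta \Big\}.
\]
We write $c_{v,\delta}$ for its second variable minus its first. This is a balanced vector of displacement $\sum_k f_{v,k} - \delta$.
\end{itemize}
All of these cells are affinely independent. Let $A$ be their Cayley configuration, and let $H$ be the set of the $4h$ variables in the heavy cells.

Now choose a side, distinct elements $v, v' \in V$, a sign $\sigma$, and a path $p$ on the opposite side. Let $\delta$ be the displacement of $p$. To these data we attach the vectors
\begin{equation}\label{eq:gear}
    g = F_{v'}^\sigma - F_v^\sigma,
    \qquad
    r = \sigma \Big( p + c_{v,\delta} - \sum_{k=1}^K E_{v,k}^\sigma \Big).
\end{equation}
Both are balanced and have displacement zero, so they are relations of $A$.

\begin{Lm}\label{lm:faces}
The pair \eqref{eq:gear} is a $K$-gear on a face $G$ of $A$, with $y = y_v^\sigma$. Its monomial $a'$ is divisible by a variable of $H$.
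\end{Lm}

\begin{proof}
We apply Fact~\ref{fact:cayley_face}. Let $J$ contain the connector appearing in $r$, together with the cells $S_v^\sigma$ and $S_{v'}^\sigma$ and all heavy cells of the chosen side. The remaining members of $J$ lie on the opposite side and depend on the form of $p$.
\begin{itemize}
\item If $p = F_u^\tau$, we add $S_u^\tau$ and all heavy cells of the opposite side, and we take $\varphi = 0$.
\item If $p = \sum_u E_{u,k(u)}^{\tau(u)}$, we add the cells $S_u^{\tau(u)}$ for $u \in V$, and we let $\varphi$ be the coefficient of the basis vector $e_0$ of the opposite side. This discards the variables $z_u^{\tau(u)}$ and keeps every other variable of the cells in $J$.
\end{itemize}
In both cases we obtain a face $G$ which contains the supports of $g$ and $r$.

The support of $g$ consists of $y_v^\sigma, z_v^\sigma, y_{v'}^\sigma, z_{v'}^\sigma$ and the variables $t_i, t_i'$ of the chosen side with $v_i \neq v_i'$. The support of $r$ consists of $y_v^\sigma$, the variables $x_{v,k}^\sigma$, the two variables of the connector, and the support of $p$. So the two supports meet only in $y_v^\sigma$. There $g$ has coefficient $1$ and $r$ has coefficient $K$, and all their other nonzero coefficients are $\pm 1$. The variables $z_{v'}^\sigma$ and $z_v^\sigma$ show that $a$ and $a'$ are nonzero, and the connector shows that $b$ and $b'$ are nonzero. This proves condition (i) of Definition~\ref{df:gear}. Since $v_i \neq v_i'$ for some $i$, one of $t_i$ and $t_i'$ divides $a'$.

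Let $G_0$ be obtained from $G$ by deleting $z_{v'}^\sigma$ and the second variable of the connector. The nonzero positions in $G_0$ are, up to sign, distinct vectors among the $e_i$ ($i \geq 1$) and the $f_{u,k}$ of the two sides, together with at most one vector from each side of the form $e_0 + \sum_i u_i e_i$. They form part of a basis of $N$. By Fact~\ref{fact:basis}, the map $A$ sends $\Z^{G_0}$ isomorphically onto a direct summand of the ambient lattice.

On the two deleted variables, $g$ has coordinates $(1,0)$ and $r$ has coordinates $(0,\sigma)$. Hence $\Z^G = \Z^{G_0} \oplus \Z g \oplus \Z r$. Conditions (ii) and (iii) follow.
\end{proof}

\subsection{No term order avoids the gears}

\begin{Prop}\label{prop:order}
For every term order on the variables of $A$, one of the pairs \eqref{eq:gear} satisfies $r \succ Kg \succ 0$.
\end{Prop}

\begin{proof}
For $s = 1, 2$, let $\Lambda_s \in \Z^X$ be the largest of the differences $p - p'$, where $p$ and $p'$ range over the paths on side $s$ having equal displacements. Distinct paths with equal displacements exist, so $\Lambda_s \succ 0$. By symmetry we may assume that $\Lambda_1 \preceq \Lambda_2$. We will find $g$ on side $1$ and $p$ on side $2$. Put
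\[
    \theta = \frac{4}{n} \Lambda_1.
\]
The vectors $F_v^\sigma$ and $E_{v,k}^\sigma$ below all belong to side $1$.

Fix a sign $\sigma$ and arrange the $n$ distinct vectors $F_v^\sigma$ in increasing order. They are paths of displacement $e_0$, so the sum of the $n-1$ consecutive differences is at most $\Lambda_1$. Fewer than $n/4$ of these differences can exceed $\theta$. Allowing also for the largest vector, we see that for all but at most $n/4$ elements $v \in V$ there is some $v' \neq v$ with
\begin{equation}\label{eq:small_g}
    0 \prec F_{v'}^\sigma - F_v^\sigma \preceq \theta.
\end{equation}

Next, for $v \in V$ let
\[
    \eta_v = \max_{1 \leq k \leq K} \big| E_{v,k}^+ - E_{v,k}^- \big|.
\]
Choose $k(v)$ and a sign $\tau(v)$ such that $\eta_v = E_{v,k(v)}^{\tau(v)} - E_{v,k(v)}^{-\tau(v)}$. Summing over $v$ expresses $\sum_v \eta_v$ as the difference of two paths with the same displacement. Thus $\sum_v \eta_v \preceq \Lambda_1$, and fewer than $n/4$ elements $v$ satisfy $\eta_v \succ \theta$.

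In all we have excluded fewer than $3n/4$ elements of $V$. So there is a single $v$ such that $\eta_v \preceq \theta$ and such that, for each of the two signs $\sigma$, some $v'$ (depending on $\sigma$) satisfies \eqref{eq:small_g}. Write $g^+$ and $g^-$ for the two differences in \eqref{eq:small_g}.

Let $p^+$ and $p^-$ be paths on side $2$, with a common displacement $\delta$, such that $p^+ - p^- = \Lambda_2$. For each sign $\sigma$, put
\[
    r^\sigma = \sigma \Big( p^\sigma + c_{v,\delta} - \sum_{k=1}^K E_{v,k}^\sigma \Big).
\]
Then $(g^\sigma, r^\sigma)$ is one of the pairs \eqref{eq:gear}. The same connector occurs in $r^+$ and $r^-$, with opposite signs. Therefore
\[
    r^+ + r^- = \Lambda_2 - \sum_{k=1}^K \big( E_{v,k}^+ - E_{v,k}^- \big)
    \succeq \Lambda_1 - K\theta
    = \Big( \frac{n}{4} - K \Big) \theta
    \succ 2K\theta,
\]
where the last step uses $n > 12K$. It follows that $r^\sigma \succ K\theta \succeq K g^\sigma \succ 0$ for at least one sign $\sigma$.
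\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cayley}]
Let $\mathcal G$ consist of the faces given by Lemma~\ref{lm:faces}, for all choices of the data in \eqref{eq:gear}. They are saturated by Lemma~\ref{lm:gear}(a), and they have squarefree initial ideals by Lemma~\ref{lm:gear}(b). Given a term order, Proposition~\ref{prop:order} and Lemma~\ref{lm:gear}(c) produce a face in $\mathcal G$ with critical monomial $Ka' + b$. Since $a'$ is divisible by a variable of $H$, this monomial has degree at least $K$ in those variables.
\end{proof}

\section{Chimneys}\label{sec:chimneys}

\subsection{A chimney without a roof}
A chimney over a polyhedron is the region above it lying between a floor and a roof, both of which are usually taken to be affine; see \cite[\S 2.2]{HPPS} and \cite[\S 4]{CLL}. To prove Theorem~\ref{thm:chimney} we omit the roof and use a convex, piecewise linear floor. The floor agrees with $w$ over the given faces and drops steeply to $0$ away from them.

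\begin{proof}[Proof of Theorem~\ref{thm:chimney}]
Let $C = \Cone(X)$. For each $j$, choose a functional $\varphi_j \colon M \to \Z$ exhibiting $G_j$ as a face. Then $\varphi_j \geq 0$ on $C$ and $C \cap \ker \varphi_j = \Cone(G_j)$. The pointed rational cones
\[
    C_j = \{ q \in C \mid \varphi_j(q) \leq \varphi_i(q) \text{ for all } i \}
\]
cover $C$, and $C_j$ contains $\Cone(G_j)$. Choose a positive integer $R$ which is an upper bound for $w$ on the Hilbert bases of all the $C_j$. Put $\psi_j = w - R\varphi_j$, so that $\max_i \psi_i = \psi_j$ on $C_j$. Our chimney is the pointed rational cone
\[
    C' = \{ (q, \ell) \in C \times \R \mid \ell \geq 0 \text{ and } \ell \geq \psi_j(q) \text{ for all } j \}.
\]
Let $C_0'$ be its face $\{\ell = 0\}$. We let $A'$ consist of the following vectors, all of which lie in $C'$:
\begin{itemize}
\item the vector $(Ax, w(Ax))$ for each $x \in X$;
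\item the vector $(0,1)$;
\item each element of the Hilbert basis of $C_0'$ which has not already been listed.
\end{itemize}
Properties (a) and (c) are then clear.

We show that these vectors generate the monoid of lattice points of $C'$, which proves that $A'$ is normal. Let $(q,\ell)$ be such a lattice point, and choose $j$ with $q \in C_j$. Write $q$ as a sum of elements of the Hilbert basis of $C_j$. A summand on which $\varphi_j \geq 1$ satisfies $\psi_j \leq 0$, by the choice of $R$. A summand on which $\varphi_j = 0$ lies in $\Cone(G_j)$. Since $G_j$ is saturated, it is a sum of vectors $Ax$ with $x \in G_j$. For such $x$ we have $\psi_j(Ax) = 1$ if $x \in H$, and $\psi_j(Ax) = 0$ otherwise. Collecting terms, we obtain
\[
    q = Ax_1 + \dots + Ax_k + q_0,
\]
where $x_1, \dots, x_k \in G_j \cap H$ (possibly with repetitions) and where $q_0 \in C_j \cap M$ satisfies $\psi_j(q_0) \leq 0$.

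If $\ell \geq k$, then
\[
    (q,\ell) = \sum_{i=1}^{k} (Ax_i, 1) + (\ell - k)(0,1) + (q_0, 0),
\]
and $(q_0,0)$ is a lattice point of $C_0'$. If $\ell < k$, put $q_1 = Ax_{\ell+1} + \dots + Ax_k + q_0$. This point lies in $C_j$, and $\psi_j(q_1) = \psi_j(q) - \ell \leq 0$. So $(q_1, 0)$ is a lattice point of $C_0'$, and
\[
    (q,\ell) = \sum_{i=1}^{\ell} (Ax_i, 1) + (q_1, 0).
\]
In both cases $(q,\ell)$ is a sum of vectors of $A'$.

It remains to prove (b). The functional
\[
    (q, \ell) \longmapsto \big( \ell - \psi_j(q) \big) + \varphi_j(q)
\]
is nonnegative on $C'$. It vanishes there exactly when $q \in \Cone(G_j)$ and $\ell = w(q)$. Among the vectors of the first kind, it therefore vanishes precisely on those with $x \in G_j$, and it is positive on $(0,1)$. Suppose that it vanishes on an element $(q,0)$ of the Hilbert basis of $C_0'$. Since $G_j$ is saturated and $w(q) = 0$, the vector $(q,0)$ is a sum of vectors $(Ax,0) \in C_0'$ with $x \in G_j \setminus H$. Being irreducible, it equals one of them. So the functional is positive on all vectors of the third kind.
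\end{proof}

\subsection{Splitting variables}
The configuration $A'$ need not be graded. We remedy this by replacing each variable by a product of new variables. Splitting a single variable $x$ in two replaces the dual cone $C^\vee$ by the chimney
\[
    \{ (\xi, t) \in C^\vee \times \R \mid 0 \leq t \leq \xi(Ax) \},
\]
which is the operation underlying Nakajima's classification \cite{Nakajima}; see also \cite{DHZ}. We will not need this description, since the required properties can be read off from the relations.

\begin{Prop}\label{prop:split}
Let $A$ be a normal configuration in $M$ with variable set $X$. Let $\omega \colon M \to \Z$ be a linear functional such that $\omega_x := \omega(Ax) \geq 2$ for all $x \in X$. Then there is an IDP polytope $P$, whose only lattice points are its vertices, such that:
\begin{enumerate}[(a)]
\item $\dim P < \sum_{x \in X} \omega_x$;
\item every term order for $I_P$ induces a term order on $\N^X$, and each critical monomial $u$ of $A$ for the induced order gives a critical monomial of $P$ of degree $\sum_x \omega_x u_x$.
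\end{enumerate}
\end{Prop}

\begin{proof}
Let $Y = \{ (x,i) \mid x \in X,\ 1 \leq i \leq \omega_x \}$, and let $\iota \colon \R^X \to \R^Y$ be the linear map sending $x$ to $\sum_i (x,i)$. For $b \in \Z^Y$, define $\mu(b) \in \Z^X$ by $\mu(b)_x = \min_i b_{(x,i)}$. Then for all $z \in \R^X$,
\begin{equation}\label{eq:min}
    b + \iota(z) \geq 0 \quad \Longleftrightarrow \quad \mu(b) + z \geq 0.
\end{equation}
Write $L = \ker A \subseteq \Z^X$. It is a direct summand of $\Z^X$, and $\iota(\Z^X)$ is a direct summand of $\Z^Y$. So $\Z^Y / \iota(L)$ is a lattice. Let $B$ be the quotient map from $\Z^Y$ onto it. The sum of the coordinates of $\iota(z)$ is $\omega(Az)$, which vanishes for $z \in L$. Hence $B$ is a graded configuration.

We check that $B$ is normal. Suppose that $b \in \Z^Y$ and $Bb \in \Cone(Y)$. Then $b + \iota(z) \geq 0$ for some $z \in L \otimes \R$. By \eqref{eq:min}, the lattice point $A\mu(b)$ lies in $\Cone(X)$. Since $A$ is normal, there is some $z' \in L$ with $\mu(b) + z' \geq 0$. By \eqref{eq:min} again, $b + \iota(z') \in \N^Y$, and this monomial has the same image under $B$ as $b$.

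Thus the vectors of $B$ are the lattice points of an IDP polytope $P$, and $\dim P < |Y|$, which is (a). For $i \neq i'$, the functional $b \mapsto b_{(x,i)} - b_{(x,i')}$ descends to the quotient lattice. It equals $1$ on the variable $(x,i)$ and is nonpositive on all the others. As $\omega_x \geq 2$, the vectors of $B$ are therefore distinct vertices of $P$, and $I_P = I_B$.

Given a term order on $\N^Y$, pull it back along $\iota$ to a term order on $\N^X$. By \eqref{eq:min}, a monomial $b \in \N^Y$ is standard for $B$ if and only if $\mu(b)$ is standard for $A$. Let $u$ be critical for $A$. Then $\iota(u)$ is not standard, since $\mu(\iota(u)) = u$. If $b$ is a proper divisor of $\iota(u)$, then $\mu(b)$ is a proper divisor of $u$, and so $b$ is standard. Hence $\iota(u)$ is critical. Its degree is $\sum_x \omega_x u_x$.
\end{proof}

\noindent
We can now assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
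Choose $h$ and $K$ such that
\[
    C(4h+1) < K \qquad \text{and} \qquad 12K < 2^h.
\]
Let $A$, $H$ and $\mathcal G$ be as in Theorem~\ref{thm:cayley}. Let $w$ be the sum of the coordinates on $\Z^I$ indexed by the heavy cells. It equals $1$ on the variables of $H$ and $0$ on the others. Theorem~\ref{thm:chimney} gives a normal configuration $A'$ in which every member of $\mathcal G$ is a face. These faces have the same relations in $A'$ as in $A$, by part (a) of that theorem.

Let $\ell$ denote the last coordinate, and fix an integral functional $\omega_0$ which is at least $2$ on every vector of $A'$. Let $c_0$ be the sum of its values on these vectors. For a positive integer $T$, apply Proposition~\ref{prop:split} to $A'$ and $\omega = \omega_0 + T\ell$. Since $\ell$ equals $1$ on $4h+1$ variables and $0$ on the rest, we obtain an IDP polytope $P_T$ with
\[
    \dim P_T < (4h+1)T + c_0.
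\]

Take any term order for $I_{P_T}$. It induces one on the variables of $A'$, and hence on those of $A$. By Theorem~\ref{thm:cayley}(b), some face in $\mathcal G$ has a critical monomial $u$ of degree at least $K$ in the variables of $H$. By Fact~\ref{fact:face}, $u$ is critical for $A'$. We have $\omega \geq T$ on each variable of $H$, so Proposition~\ref{prop:split}(b) gives a critical monomial of $P_T$ of degree at least $KT$. Thus every Gr\"obner basis of $I_{P_T}$ has an element of degree at least $KT$.

Finally, given a large integer $d$, let $T = \lfloor (d - c_0)/(4h+1) \rfloor$. Let $P$ be the iterated lattice pyramid over $P_T$ of dimension $d$. It is again IDP with no lattice points other than its vertices. It has $P_T$ as a face, so the lower bound $KT$ persists by Fact~\ref{fact:face}. The constant $c_0$ does not depend on $d$, and so $KT/d \to K/(4h+1) > C$ as $d \to \infty$.
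\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CM}]
Let $P$ be given by Theorem~\ref{thm:main} with $C = 2$, and let $d = \dim P$. Let $J$ be a monomial initial ideal of $I_P$ in the polynomial ring $S$. Then $S/J$ has the same Hilbert series as $S/I_P$. Since $P$ is IDP, this is the Ehrhart series $h^*(t)/(1-t)^{d+1}$ of $P$, in which $\deg h^* \leq d$. If $S/J$ were Cohen--Macaulay, its Castelnuovo--Mumford regularity would equal $\deg h^*$ \cite[Chapter 4]{Eisenbud}. The ideal $J$ would then be generated in degree at most $d+1$. But it has a minimal generator of degree greater than $2d$.
\end{proof}

\begin{Rk}
The values $h = 9$ and $K = 42$ satisfy $12K < 2^h$ and $K > 4h+1$. They therefore already give negative answers to both parts of Question~\ref{qn:sturmfels}. The resulting polytopes have enormous dimension, and we have not tried to reduce it.
\end{Rk}

\section{Relationship to the literature}\label{sec:literature}

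Gr\"obner bases of toric ideals are studied in commutative algebra, in the theory of lattice polytopes, and in integer programming. We begin with the last of these, where our result has a simple meaning.

Let $A$ be an integer matrix, and consider the programs
\[
    \min \{ c \cdot u \mid Au = q,\ u \geq 0,\ u \text{ integral} \}
\]
for a fixed cost vector $c$ and varying $q$, with ties broken by a term order. The reduced Gr\"obner basis of $I_A$ is the minimal test set for this family \cite{Thomas}. A critical monomial is a feasible point which is not optimal. Every better point has support disjoint from it, since otherwise a common variable could be cancelled. In this language our main result reads as follows.

\begin{Restatement}
For every $C > 0$ there is an integer matrix $A$, whose columns form the Hilbert basis of a cone and lie in an affine hyperplane missing the origin, with the following property. For every cost vector, some program in the family has a feasible, non-optimal point whose $\ell_1$-distance from every better feasible point exceeds $C \cdot \operatorname{rank} A$.
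\end{Restatement}

We turn to the affirmative results on Question~\ref{qn:sturmfels}. A regular unimodular triangulation of a $d$-polytope gives a squarefree initial ideal \cite[Chapter 8]{GBCP}, which is Cohen--Macaulay and generated in degree at most $d+1$. Many classes of polytopes with such triangulations are surveyed in \cite{HPPS}. The lattice weak Minkowski summands of smooth combinatorial products of simplices \cite{CLL} and the smooth reflexive polytopes of dimension at most nine \cite{Reflexive} even have quadratic triangulations. A configuration is \define{$\Delta$-normal} if it has a regular triangulation $\Delta$ such that the vectors lying in each maximal cone of $\Delta$ generate all of its lattice points. Ho\c{s}ten and Thomas \cite{HT} showed that such a configuration has an initial ideal without embedded primes. O'Shea and Thomas \cite{OT} showed that it has a Cohen--Macaulay initial ideal, generated in degree at most $d+1$ in the graded case. They also gave normal configurations which are not $\Delta$-normal.

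On the negative side, the closest precursor that we know is the example of Ohsugi and Hibi \cite{OH}. They rule out a squarefree initial ideal by exhibiting several inequalities on the term order which cannot all hold. The cancellation of the connector in the proof of Proposition~\ref{prop:order} is an argument of the same kind. What is added here is the pigeonhole step, which forces a large \emph{ratio} between two relations, and Theorem~\ref{thm:chimney}, which spares us from checking the normality of the whole configuration. An example of Matusevich, discussed in \cite{OT}, shows that a Cohen--Macaulay toric ideal need not have a Cohen--Macaulay initial ideal. That example is not normal.

Two of our tools have a history of their own. A Cayley sum of segments is a Lawrence lifting, whose use in the study of Gr\"obner bases is classical \cite[Chapter 7]{GBCP}. Cayley sums of boxes were recently used by Ferroni \cite{Ferroni} to disprove the unimodality conjecture for $h^*$-vectors of IDP polytopes. His examples have quadratic triangulations, so they do not bear on Question~\ref{qn:sturmfels}.

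We close with the limits of our result. It concerns the toric coordinates, as does Question~\ref{qn:sturmfels}. After a generic linear change of coordinates over an infinite field, the reverse lexicographic initial ideal of $I_P$ is generated in degree at most $d+1$, by the theorem of Bayer and Stillman \cite{BS}. We make no claim that our polytopes are smooth or Gorenstein. We do not decide whether every normal toric ideal has an initial ideal without embedded primes, a problem arising from \cite{HT}. Nor do we know whether the least degree of a Gr\"obner basis of $I_P$, for IDP polytopes $P$, is bounded by \emph{some} function of $\dim P$. Theorem~\ref{thm:main} shows that any such function must grow faster than linearly.

\end{document}
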